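\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[shortlabels]{enumitem}
\usepackage{algpseudocode}

\floatstyle{ruled}
\newfloat{algo}{htp}{lop}
\floatname{algo}{Algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Elim}{Elim}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Walls}{Walls}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\size}{size}
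\newcommand{\up}{\mathsf{up}}
\newcommand{\down}{\mathsf{down}}
\newcommand{\cut}{\mathsf{cut}}

\title[Computing the homology of semialgebraic sets]{Computing the Homology of Semialgebraic Sets\\ in Quasi-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that computes the integral homology groups of a semialgebraic subset of $\R^n$, described by $s$ polynomials of degree at most $D$, in time $(sD)^{n^{\Oh(\log n)}}$. The bound holds for every input. Earlier algorithms either take time doubly exponential in $n$, or have a cost that depends on a condition number and do not terminate on ill-posed data.
\end{abstract}

\maketitle

\section{Introduction}

Let $W\subseteq\R^n$ be a semialgebraic set described by $s$ polynomials of degree at most $D$. Its Betti numbers are at most singly exponential in $n$~\cite{GV}. It is a long-standing problem to compute them, and more generally the homology groups with their torsion, in a comparable time~\cite{BasuSurvey}. The classical method triangulates $W$ by means of a cylindrical algebraic decomposition~\cite{Collins,SchwartzSharir} and costs $(sD)^{2^{\Oh(n)}}$. As far as we know, this has remained the best worst-case bound.

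Progress has followed two routes. The first restricts the homological degree. Basu, Pollack and Roy~\cite{BPR08} covered a semialgebraic set by contractible sets in single exponential time and deduced its first Betti number. By iterating this construction, Basu~\cite{Basu06} computed the first $\ell$ Betti numbers, and Basu and Karisani~\cite{BasuKarisani} a simplicial complex with the same first $\ell$ homology groups, in time $(sD)^{n^{\Oh(\ell)}}$. For $\ell$ proportional to $n$ this is again doubly exponential.

The second route restricts the data. B\"urgisser, Cucker and Lairez~\cite{BCL} computed all the homology groups of a basic semialgebraic set with $((s+n)D\delta^{-1})^{\Oh(n^2)}$ operations, where $\delta$ is the normalized distance from the input to the set of ill-posed systems. For Gaussian data with $N$ coefficients, this is $((s+n)D)^{\Oh(n^3)}$ with probability at least $1-((s+n)D)^{-n}$, and $2^{\Oh(N^2)}$ with probability at least $1-2^{-N}$. B\"urgisser, Cucker and Tonelli-Cueto~\cite{BCT1,BCT2} extended these results to arbitrary Boolean formulas and sharpened the estimates. The cost of all these algorithms is unbounded already for fixed $n$, $s$ and $D$, and singular sets are beyond their scope.

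\subsection*{Main result}
We remove the condition number and the exceptional set, at the price of a quasi-polynomial exponent. The input consists of polynomials $f_1,\dots,f_s\in\R[X_1,\dots,X_n]$ of degree at most $D$, with $n,D\ge2$, and of a Boolean formula $\Phi$ in the atoms $f_i<0$, $f_i=0$, $f_i>0$. We write $W\subseteq\R^n$ for the set defined by $\Phi$ and $\size(\Phi)$ for the number of its symbols. Homology is singular homology with integer coefficients.

\begin{theorem}\label{thm:main}
A deterministic algorithm, \textsc{Homology}, computes the Betti numbers and torsion coefficients of\/ $W$ in all degrees, and the following holds for every input.
\begin{enumerate}[(i)]
\item The number of arithmetic operations and comparisons in $\R$ is at most
\[
\size(\Phi)\,(sD)^{n^{\Oh(\log n)}}.
\]
\item If the coefficients are integers of at most $\tau$ bits, the number of bit operations is at most $(\tau\size(\Phi))^{\Oh(1)}(sD)^{n^{\Oh(\log n)}}$.
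\item The torsion subgroup of $H_*(W)$ has order at most $2^{(sD)^{n^{\Oh(\log n)}}}$.
\end{enumerate}
\end{theorem}

All implied constants are absolute. Thus the whole homology is obtained in the time that the bounds of~\cite{Basu06,BasuKarisani} allot to the first $\Oh(\log n)$ groups. For the systems of~\cite{BCL} we have $N\ge\max\big(s,\binom{n+D}{n}\big)$. So as soon as $D\ge C\log n$, for a suitable constant $C$, the cost in~(i) is $2^{\Oh(N)}$ on all inputs. Item~(iii) should be compared with the bounds, triply exponential in the dimension, that come from cell decompositions~\cite{KweonVenkatesh}.

The theorem falls short of the bound one would like, namely $(sD)^{n^{\Oh(1)}}$, which we leave open. Our recursion has depth $\log_2n$, and each level multiplies the exponent by a polynomial in $n$. On well-conditioned data the bounds of~\cite{BCL,BCT2} therefore remain smaller than ours; running their algorithm alongside ours achieves the smaller of the two costs. Our algorithm uses exact arithmetic and we make no claim of numerical stability.

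\subsection*{Overview}
Cylindrical decomposition squares the degrees each time a variable is eliminated. Most of the hypersurfaces so created are irrelevant to topology: for a projection that forgets any number of variables, the homology of the fibers is constant on the parts of a partition of single exponential complexity (Section~\ref{sec:elim}). We therefore split the variables into two halves. A first recursive call replaces the chain complex of the set by a complex on the base, built from the homology of the fibers. A second recursive call treats the base, with this homology as coefficients, and ignores the hypersurfaces used in the first. Section~\ref{sec:chains} sets up the coefficients that this requires.

The difficulty is to combine the two halves without multiplying their exponents. In Section~\ref{sec:short} we measure an operator on chains by its \emph{length}, the number of elementary geometric moves that lead from the support of its argument to the support of its value. Lengths add under composition, and the two halves can be combined with polynomially many compositions. The operators themselves are never computed. Their existence shows that $H_k$ can be read from two explicit sets, of dimensions at most $k$ and $k+1$, and Section~\ref{sec:algo} turns this into an algorithm.

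Several ingredients have precedents. Section~\ref{sec:elim} proves, in the form we need, results close to those of Basu and Vorobjov on fibers~\cite{BasuVorobjov}, of Basu on direct images of sheaves~\cite{BasuSheaves}, and of~\cite{BPR08} on contractible covers. Lemma~\ref{lem:lift} is a variant of the homological perturbation lemma~\cite{Brown}, used here much as in effective homology~\cite{RubioSergeraert}. Halving the dimension is the principle of the fast roadmap algorithms~\cite{BasuRoy,SafeySchost}. Low-dimensional subsets that carry the homology were studied by Basu and Percival~\cite{BasuPercival}, who obtained single exponential bounds for $H_1$. The new contributions are the notion of length and Theorem~\ref{thm:short}, whose key step is Proposition~\ref{prop:normal}.

\section{Chains with constructible coefficients}\label{sec:chains}

This section fixes notation and recalls standard material. We freely use semialgebraic triangulations and Hardt's triviality theorem~\cite[Ch.~9]{BCR}.

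\subsection{Families of polynomials}
Let $I=[0,1]$ and $0\le j\le n$; the cube $I^0$ is a point. A \emph{family on $I^j$} is a finite subset of $\R[X_1,\dots,X_j]$ that contains $X_i$ and $1-X_i$ for all $i\le j$. Its \emph{sign sets} are the nonempty subsets of $I^j$ obtained by prescribing the sign of every member. Its \emph{pieces} are the connected components of its sign sets; they are locally closed. The \emph{format} of a finite set of polynomials is the least $\Delta\ge2$ that bounds their number and their degrees. A semialgebraic set is stored as a set of polynomials and a list of sign vectors.

An \emph{exponential step} is a computation that, on data of format $\Delta$ in $\Oh(n)$ variables, performs $\Delta^{n^{\Oh(1)}}$ operations, returns data of format $\Delta^{n^{\Oh(1)}}$ and, on integer data, multiplies bit sizes by at most $\Delta^{n^{\Oh(1)}}$. The following are exponential steps~\cite[Ch.~11, 13, 14, 16]{BPR}: forming Collins' projection set $\Proj(\cP)$ with respect to the last variable; listing the sign sets; eliminating a bounded number of blocks of quantifiers; and describing the connected components of a semialgebraic set. A bounded number of successive exponential steps is an exponential step.

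\subsection{Cosheaves}
Triangulations are semialgebraic and simplices are open. A \emph{cosheaf} $F$ on $I^j$ assigns an abelian group $F(\sigma)$ to each simplex of some triangulation, and a homomorphism $F(\sigma)\to F(\tau)$ to each face $\tau$ of $\sigma$, functorially; see~\cite{Curry}. We identify $F$ with its pullback to any finer triangulation.

A \emph{$k$-chain} is a sum $c=\sum\sigma\otimes v_\sigma$ over oriented $k$-simplices, with $v_\sigma\in F(\sigma)$, taken up to subdivision. With the usual boundary $\partial$, in which the coefficients are pushed along the maps $F(\sigma)\to F(\tau)$, chains form a complex $C(I^j;F)$ that depends exactly on $F$. The \emph{support} $|c|$ is the closure of the union of the simplices with $v_\sigma\ne0$. For a semialgebraic set $Z$, the \emph{restriction} $c|_Z$ retains the simplices that lie in $Z$, after subdivision. Chains with constant coefficients can be pushed forward along continuous semialgebraic maps~\cite[\S3]{HLTV}.

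If $Z$ is locally closed, the chains with $c=c|_Z$ form a complex under $c\mapsto(\partial c)|_Z$. Its homology $H(Z;F)$ is the Borel--Moore homology of $Z$ with coefficients in $F$. A closed subset of $Z$ and its complement give a long exact sequence. For a closed semialgebraic $S\subseteq I^j$, let $\Z_S$ be the cosheaf equal to $\Z$ on $S$ and to $0$ elsewhere. Then $C(I^j;\Z_S)$ is the complex of integer chains in $S$ and computes $H_*(S)$.

We call $F$ \emph{free} if all $F(\sigma)$ are free, possibly of infinite rank. We call it \emph{adapted} to a family $\cP$ if it is constant on every piece $U$ of $\cP$. This means that the groups $F(\sigma)$, for $\sigma\subseteq U$, are identified with one group $F_U$ so that the maps between them become the identity. Every cosheaf $H$ has a canonical free resolution
\begin{equation}\label{eq:res}
0\to G^1\xrightarrow{\ \nu\ }G^0\to H\to0,
\end{equation}
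where $G^0(\sigma)$ is the free abelian group on the set $H(\sigma)$. If $H$ is adapted to $\cP$, so are $G^0$ and $G^1$.

\subsection{The homology of the fibers}\label{sec:leray}
Let $\pi\colon I^j\to I^m$ be the projection on the first $m$ coordinates and let $F$ be a cosheaf on $I^j$. By Hardt's theorem, $I^m$ has a triangulation over whose simplices $\pi$ is trivial, compatibly with a triangulation carrying $F$. For a simplex $\sigma$ of $I^m$, let $\cH_q(\sigma)$ be the $q$th homology group of the complex of chains whose support lies over the open star of $\sigma$. The inclusions of stars make $\cH_q=\cH_q(F)$ a cosheaf on $I^m$. For $b\in\sigma$, inclusion induces an isomorphism
\begin{equation}\label{eq:stalk}
H_q(\pi^{-1}b;F)\simeq\cH_q(\sigma).
\end{equation}
Indeed, the star is exhausted by closed cones with apex $b$. Such a cone minus its apex is a finite union of half-open cells $\rho\times(0,1]$ over which $\pi$ is trivial, so its preimage has no Borel--Moore homology. By~\eqref{eq:stalk}, $\cH_q$ does not change when the triangulation is refined, and it vanishes for $q>j-m$.

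Let $\Fil_p$ be the subcomplex of the chains $c$ with $\dim\pi|c|\le p$. This filtration yields the Leray spectral sequence of $\pi$, whose first page is
\begin{equation}\label{eq:leray}
E^1_{p,q}=H_{p+q}(\Fil_p/\Fil_{p-1})\simeq C_p(I^m;\cH_q),\qquad d^1=\partial.
\end{equation}
To see this, note that $E^1_{p,q}$ is the direct limit, over the triangulations of $I^m$, of the groups $\bigoplus_{\dim\sigma=p}H_{p+q}(\pi^{-1}\sigma;F)$, and apply the K\"unneth formula and~\eqref{eq:stalk}. The component of $d^1$ from $\sigma$ to a facet $\tau$ can be computed, by Hardt's theorem again, over an arc that enters $\sigma$ at a generic point of $\tau$; there it is the map $\cH_q(\sigma)\to\cH_q(\tau)$, with the incidence sign. Under~\eqref{eq:leray}, the class of a chain $c$ is supported in $\pi|c|$.

\section{Constancy of the homology of the fibers}\label{sec:elim}

The goal of this section is the following statement. What matters is that all the variables $X_{m+1},\dots,X_j$ are removed in one step, and that the output does not depend on the cosheaf.

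\begin{proposition}\label{prop:elim}
Given $m<j$ and a family $\cP$ on $I^j$, an exponential step computes a family $\Elim_m(\cP)$ on $I^m$ with the following property: if $F$ is adapted to $\cP$, then every $\cH_q(F)$ is adapted to $\Elim_m(\cP)$.
\end{proposition}

We first make the $\cH_q$ locally constant and then remove their monodromy.

\subsection{Small parameters}
For a degree bound $\Delta$ and $0<\eta<1$, consider the connected region
\begin{equation}\label{eq:region}
R_\eta=\{t\in\R^r\mid 0<t_1\le\eta,\ \ 0<t_{i+1}\le t_i^{\Delta+1}\text{ for }1\le i<r\}.
\end{equation}
In a nonzero polynomial in $t$ of degree at most $\Delta$, call \emph{dominant} the monomial with the least exponent of $t_r$, ties being broken by $t_{r-1}$, and so on. On $R_\eta$, every other monomial of the polynomial is at most $\eta$ times the dominant one. Indeed, if $i$ is the last index at which the exponents differ, the ratio is at most $t_it_{i-1}^{-\Delta}\le\eta$, or at most $t_1$ if $i=1$.

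We write $1\gg t_1\gg\dots\gg t_r$ when these positive numbers are chosen successively, each small enough in terms of the previous ones. Such a $t$ lies in $R_\eta$.

\begin{lemma}\label{lem:corner}
Let $\Sigma\subseteq\R^m\times\R^r$ be defined by sign conditions on finitely many polynomials $A(b,t)$, and suppose that each fiber $\Sigma_b\subseteq\R^r$ has empty interior. Let $\cR$ be a family on $I^m$ containing the coefficients of these polynomials with respect to $t$. If $K$ is a compact subset of a piece of $\cR$, then $K\times\{t\}$ is disjoint from $\Sigma$ for $1\gg t_1\gg\dots\gg t_r$.
\end{lemma}

\begin{proof}
On the piece, either $A(b,\cdot)$ is always zero, or its dominant monomial is independent of $b$ and has a coefficient of constant sign, bounded away from zero on $K$. So every $A$ has constant sign on $K\times R_\eta$ for small $\eta$. This product is therefore contained in $\Sigma$ or disjoint from it. The first case is excluded because $R_\eta$ has interior points.
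\end{proof}

We will apply this to thickenings of a sign set $Z$ of a family on $I^j$. Let $f$ be the sum of the squares of the members that vanish on $Z$, and $g$ the product of the squares of the others. Let $O\subseteq\R^j$ be the open set where the latter members have the prescribed signs, so that $Z=O\cap\{f=0\}$. For $\delta>0$ and $\e\ge0$ put
\[
Z_{\delta,\e}=\{x\in O\mid g(x)\ge\delta,\ f(x)\le\e\}.
\]
This set is closed because $g$ vanishes on the boundary of $O$, and bounded because the family contains $X_i$ and $1-X_i$. Recall also that, for any compact semialgebraic $K$ and small $\e$, the set $K\cap\{f=0\}$ is a deformation retract of $K\cap\{f\le\e\}$.

\subsection{Local constancy}

\begin{lemma}\label{lem:local}
Given $m<j$ and a family $\cP$ on $I^j$, an exponential step computes a family $\cR$ on $I^m$ such that, for every $F$ adapted to $\cP$, the cosheaves $\cH_q(F)$ are locally constant on the pieces of $\cR$.
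\end{lemma}

\begin{proof}
For each sign set $Z$ of $\cP$, let $\Sigma$ be the set of $(b,\delta,\e)\in\R^m\times\R^2$ such that $\delta$ is a critical value of $g(b,\cdot)$, or $\e$ is one of $f(b,\cdot)$, or $(\delta,\e)$ is one of $(g,f)(b,\cdot)$. Its fibers have empty interior by Sard's theorem. We describe these sets without quantifiers and let $\cR$ collect the coefficients required by Lemma~\ref{lem:corner}.

Let $\gamma$ be a compact semialgebraic arc in a piece of $\cR$ and let $b\in\gamma$. We claim that
\begin{equation}\label{eq:arc}
H(\pi^{-1}b;F)\to H(\pi^{-1}\gamma;F)\quad\text{is an isomorphism.}
\end{equation}
Write $Y^b\subseteq Y^\gamma$ for the parts of a set $Y$ lying over $b$ and over $\gamma$. Listing the sign sets by decreasing number of zeros filters $I^j$ by closed sets. By the five lemma, it is enough to show that $H(Z^b;F)\to H(Z^\gamma;F)$ is an isomorphism for each sign set $Z$.

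Take $1\gg\delta\gg\e$. By Lemma~\ref{lem:corner} and compactness, over a neighborhood of $\gamma$ in $\R^m$ the set $Z_{\delta,\e}$ is a manifold with corners, and its projection is proper and is a submersion on every face. By Ehresmann's theorem the projection is locally trivial there, compatibly with the faces. Hence $Y^b\subseteq Y^\gamma$ is a homotopy equivalence for $Y=Z_{\delta,\e}$ and for $Y=Z_{\delta,\e}\cap\{g=\delta\}$. The four sets involved deformation retract onto their intersections with $\{f=0\}$, so the same holds for $Y=Z\cap\{g\ge\delta\}$ and $Y=Z\cap\{g=\delta\}$. These sets are compact and $F$ is locally constant on them. Therefore
\[
H(Z^b\cap\{g>\delta\};F)\simeq H(Z^\gamma\cap\{g>\delta\};F).
\]
Finally, $Z^b\cap\{g\le\delta\}$ and $Z^\gamma\cap\{g\le\delta\}$ are products with $(0,\delta]$, by Hardt's theorem, and have no Borel--Moore homology. This proves~\eqref{eq:arc}.

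Now let a simplex $\sigma$ and its face $\tau$ lie in the same piece of $\cR$. Apply~\eqref{eq:arc} at both ends of an arc that starts in $\tau$ and continues in $\sigma$. With~\eqref{eq:stalk}, this shows that $\cH_q(\sigma)\to\cH_q(\tau)$ is an isomorphism.
\end{proof}

\subsection{Monodromy}

\begin{lemma}\label{lem:loops}
Given a family $\cR$ on $I^m$, an exponential step computes a family $\cR'\supseteq\cR$ such that every loop in a piece of $\cR'$ is null-homotopic in the piece of $\cR$ that contains it.
\end{lemma}

\begin{proof}
We may assume $m\ge1$. For each sign set $Z$ of $\cR$, define polynomials in $X,\delta,\e$ by
\[
u_m=(g-\delta)(\e-f),\qquad u_i=\Big(\det(\partial u_a/\partial X_b)_{i<a,b\le m}\Big)^2\quad(i=m-1,\dots,1).
\]
Their degrees are at most $3^m\deg u_m$. Let $\Sigma$ be the set of $(x,\delta,\e,\eta_m,\dots,\eta_1)$ such that, for some $i$, the point $(\eta_i,\dots,\eta_m)$ is a critical value of
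\[
(y_i,\dots,y_m)\mapsto(u_i,\dots,u_m)(x_1,\dots,x_{i-1},y_i,\dots,y_m).
\]
By Sard's theorem, Lemma~\ref{lem:corner} applies to $\Sigma$. We obtain $\cR'$ by adding to $\cR$ the coefficients that it requires, for all $Z$.

Let $\lambda\colon\mathbb S^1\to Z$ be a loop in a piece of $\cR'$. We choose $1\gg\delta\gg\e\gg\eta_m\gg\dots\gg\eta_1$ in the course of the argument, so that the values above are regular for all $x$ on $\lambda$. First arrange that $g>\delta$ on $\lambda$ and that $K=Z_{\delta,\e}$ retracts onto $Z_{\delta,0}\subseteq Z$. It is then enough to contract $\lambda$ in $K$. For $\theta\in\mathbb S^1$ put
\[
Y_i(\theta)=\{y\in K\mid y_a=\lambda(\theta)_a\text{ for }a\le i,\ \ u_a(y)=\eta_a\text{ for }a>i\}.
\]
We construct loops $\lambda^m=\lambda,\lambda^{m-1},\dots,\lambda^0$, homotopic in $K$, with $\lambda^i(\theta)\in Y_i(\theta)$.

Suppose that $\lambda^i$ is constructed and $i\ge1$. The function $u_i$ is positive on $\lambda^i$. For $i=m$ this is the choice of $\delta$, and for $i<m$ it is the regularity of $(\eta_{i+1},\dots,\eta_m)$. Take $\eta_i$ below its minimum on $\lambda^i$. Then $\lambda^i(\theta)$ lies in the compact set
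\[
\Gamma(\theta)=\{y\in K\mid y_a=\lambda(\theta)_a\text{ for }a<i,\ \ u_i(y)\ge\eta_i,\ \ u_a(y)=\eta_a\text{ for }a>i\}.
\]
This set is interior to $K$, since $u_m>0$ on it. It is a smooth curve on which $y_i$ is a local coordinate: this is obvious for $i=m$ and follows from $u_i\ne0$ otherwise. Its boundary is $Y_{i-1}(\theta)$, and is cut out transversally because $(\eta_i,\dots,\eta_m)$ is regular. So $\Gamma(\theta)$ is a disjoint union of arcs, each monotone in $y_i$, and by Ehresmann's theorem these curves form a fiber bundle over $\mathbb S^1$. We obtain $\lambda^{i-1}(\theta)$ by sliding $\lambda^i(\theta)$ to the end of its arc where $y_i$ is largest.

The set $Y_0(\theta)$ is finite and independent of $\theta$, so $\lambda^0$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elim}]
Take $\cR$ from Lemma~\ref{lem:local} and let $\Elim_m(\cP)$ be the family $\cR'$ of Lemma~\ref{lem:loops}. On each piece of $\cR'$, the cosheaf $\cH_q(F)$ is a local system without monodromy.
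\end{proof}

\section{Short homotopy equivalences}\label{sec:short}

This section is the core of the paper. We fix a family $\cQ$ on $I^n$ and write $\cQ_j=\cQ\cap\R[X_1,\dots,X_j]$. A cosheaf on $I^j$ is \emph{admissible} if it is free and adapted to $\cQ_j$. Unless another family is named, pieces are those of the $\cQ_j$.

\subsection{The length of an operator}
Three kinds of \emph{moves} apply to a closed semialgebraic set $A\subseteq I^j$:
\begin{align*}
\up(A)&=A\times I\subseteq I^{j+1}, &&\text{of degree }1;\\
\down(A)&=\text{the projection of $A$ in }I^{j-1}, &&\text{of degree }0;\\
\cut_f(A)&=\overline{A\setminus\{f=0\}}\cap\{f=0\}\quad(f\in\cQ_j), &&\text{of degree }-1.
\end{align*}
A \emph{word over $I^m$} is a sequence of moves that only visits cubes $I^j$ with $m\le j\le n$. Its \emph{degree} is the sum of the degrees of its moves. Words preserve inclusions and finite unions, and a word over $I^m$ does not enlarge the projection of a set in $I^m$. We write $\langle A\rangle^L_a$ for the union of the sets $w(A)$, where $w$ runs over the words over $I^m$ of degree $a$, with at most $L$ moves, that end in the cube under consideration.

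\begin{definition}\label{def:length}
Let $F$ and $F'$ be admissible and $j,j'\ge m$. An additive map $T\colon C_k(I^j;F)\to C_{k+a}(I^{j'};F')$ has \emph{length at most $L$ over $I^m$} if, for every chain $c$,
\[
|Tc|\subseteq\big\langle|c|\big\rangle^L_a\cup\big\langle|\partial c|\big\rangle^L_{a+1}
\qquad\text{and}\qquad
|\partial Tc|\subseteq\big\langle|c|\big\rangle^L_{a-1}\cup\big\langle|\partial c|\big\rangle^L_a.
\]
An \emph{operator} is a map between finite direct sums of such chain groups whose entries have finite length. Its length is the largest length of an entry.
\end{definition}

The following rules are immediate. The identity and $\partial$ have length $0$. The length of a sum is at most the \emph{maximum} of the lengths, however many terms there are. The length of a composition is at most the \emph{sum} of the lengths. Decreasing $m$ does not increase lengths. Finally, the projection of $|Tc|$ in $I^m$ is contained in that of $|c|$. In particular, operators preserve the filtration $\Fil$ of~\S\ref{sec:leray}.

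\begin{lemma}\label{lem:piece}
\begin{enumerate}[(i)]
\item Let $A\subseteq I^j$ be closed and semialgebraic, let $\sigma\subseteq A$ be a simplex of a triangulation compatible with the pieces, and let $\tau$ be a face of $\sigma$ contained in no $\cut_f(A)$. Then $\sigma$ and $\tau$ lie in the same piece.
\item Let $F$ and $F'$ be admissible on $I^j$ and let a homomorphism $F_U\to F'_U$ be given for each piece $U$. The induced map $T\colon C_k(I^j;F)\to C_k(I^j;F')$ has length at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A polynomial $f\in\cQ_j$ that is nonzero on $\tau$ has the same sign on $\sigma$. If it vanished on $\tau$ but not on $\sigma$, we would have $\tau\subseteq\cut_f(A)$. So the connected set $\sigma\cup\tau$ lies in one sign set.

(ii) Clearly $|Tc|\subseteq|c|$. Let $\tau$ be a $(k-1)$-simplex contained neither in $|\partial c|$ nor in any $\cut_f|c|$. By~(i), the simplices of $c$ adjacent to $\tau$ lie in the piece of $\tau$. So the coefficient of $\tau$ in $\partial Tc$ is the image of its coefficient in $\partial c$, which is zero.
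\end{proof}

From now on, complexes are bounded, their terms are finite direct sums of chain groups as in Definition~\ref{def:length}, and their differentials are operators. We denote such a differential by $d$, and keep $\partial$ for the boundary within a single summand. Two complexes are \emph{$L$-equivalent} over $I^m$ if there is a homotopy equivalence between them such that both differentials, both maps and both homotopies have length at most $L$. Two $L$-equivalences compose to a $3L$-equivalence.

\subsection{Correcting an approximate equivalence}
We will meet two situations in which some operators are \emph{negligible}.
\begin{enumerate}[(a)]
\item All operators are allowed, and an operator is negligible if it maps $\Fil_p$ into $\Fil_{p-1}$ for all $p$. We put $t=m+1$.
\item Every graded group comes as a direct sum of $t$ numbered parts. We allow only the operators that map each part into the parts with the same or a larger number. Those that strictly increase the number are negligible.
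\end{enumerate}
In both cases the negligible operators form an ideal, and a product of $t$ of them is zero. We write $\equiv$ for congruence modulo this ideal.

\begin{lemma}\label{lem:lift}
Let $(M,d)$ be a complex and let $N$ be a graded group of the same kind, with an operator $e$ of degree $-1$. Suppose that, modulo negligible operators, $e$ is a differential and $\iota\colon N\to M$ and $r\colon M\to N$ are inverse homotopy equivalences. Suppose that $d$, $e$, $\iota$, $r$ and the homotopies have length at most $L$. Then $N$ has a differential $d'\equiv e$ for which it is $\Oh(t^2L)$-equivalent to $M$, by maps congruent to $\iota$ and $r$.
\end{lemma}

\begin{proof}
We first reduce to the case $r\iota\equiv1$. Write $1-r\iota\equiv ek+ke$. Let $Q_i=N_i\oplus N_{i+1}$, with differential $(x,y)\mapsto(0,x)$; this complex has a contraction of length $0$. Define $\alpha\colon N\to Q$ and $\beta\colon Q\to N$ by $\alpha x=(kex,kx)$ and $\beta(x,y)=x+ey$. Modulo negligible operators these are chain maps, and $\beta\alpha=ke+ek$. Replace $M$, $\iota$, $r$ with $M\oplus Q$, $(\iota,\alpha)$, $r+\beta$. Now $r\iota\equiv1$. The new entries of $1-\iota r$ start or end in $Q$, so the contraction of $Q$ provides null-homotopies for them. Thus $\iota r\equiv1-dh-hd$ for some $h$, and all lengths are $\Oh(L)$.

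The chain map $\Pi_0=1-dh-hd$ satisfies $\Pi_0^2\equiv\Pi_0$, whence $\Pi_0^t(1-\Pi_0)^t=0$. Take $\phi\in\Z[T]$ of degree less than $2t$ such that $T^t$ divides $\phi$ and $(1-T)^t$ divides $1-\phi$. Then $\Pi=\phi(\Pi_0)$ is an idempotent chain map. Since $T(1-T)$ divides $\phi-T$, we have $\Pi\equiv\Pi_0$. Writing $1-\phi=(1-T)\chi$ and $h'=h\chi(\Pi_0)$, we get $1-\Pi=dh'+h'd$.

The operator $u=r\Pi\iota\equiv1$ has the inverse $\sum_{i<t}(1-u)^i$. Put $\iota'=\Pi\iota\equiv\iota$ and $r'=u^{-1}r\Pi\equiv r$. Then $r'\iota'=1$. Moreover $\Pi-\iota'r'$ is idempotent and negligible, hence zero. So $\iota'$ and $r'$ identify $N$ with the subcomplex $\Pi M$, and $d'=r'd\iota'$ is the required differential. All these operators are sums of products of $\Oh(t^2)$ of the given ones.
\end{proof}

\subsection{Normal models}
Let $F$ be a cosheaf on $I^j$ and $m<j$. For $0\le q\le j-m$, let $\nu\colon G^1_q\to G^0_q$ be the resolution~\eqref{eq:res} of the cosheaf $\cH_q(F)$ on $I^m$.

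\begin{definition}
A \emph{normal model of $F$ on $I^m$} is a complex that is, as a graded group, the direct sum of the $2(j-m+1)$ parts
\[
C(I^m;G^1_0),\ C(I^m;G^0_0),\ C(I^m;G^1_1),\ C(I^m;G^0_1),\ \dots,
\]
with $C_p(I^m;G^i_q)$ placed in degree $p+q+i$, and whose differential maps each part to itself by $\pm\partial$ and otherwise only to later parts.
\end{definition}

If $F$ is adapted to $\cP$, the coefficients of a normal model are adapted to $\Elim_m(\cP)$, by Proposition~\ref{prop:elim}. The next result lets us pass to these coefficients from any model on $I^m$, however many polynomials were used to build it.

\begin{proposition}\label{prop:normal}
Let $F$ be a free cosheaf on $I^j$ adapted to $\cP$, and assume $\cP\cup\Elim_m(\cP)\subseteq\cQ$. Suppose that $C(I^j;F)$ is $L$-equivalent over $I^m$, with $L\ge1$, to a complex $N$ all of whose summands are chain groups on $I^m$. Then it is $\Oh(n^2L)$-equivalent over $I^m$ to a normal model.
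\end{proposition}

\begin{proof}
Operators on $N$ do not enlarge supports, so they cannot raise the dimension of a chain. Write $d=d_0+d_1+\cdots$, where $d_i$ lowers the dimension by $i$. Fix $p$ and gather the summands of $N$ made of $p$-chains into $C_p(I^m;E)$, where $E$ is a graded admissible cosheaf.

The given equivalence and its homotopies preserve $\Fil$, so they identify the first pages of the two spectral sequences. By~\eqref{eq:leray}, we obtain a map $\kappa$ from the $d_0$-cycles of $C_p(I^m;E)$ to $C_p(I^m;\cH)$, where $\cH=\bigoplus_q\cH_q$, which identifies the $d_0$-homology with $C_p(I^m;\cH)$. It satisfies $\partial\kappa z=\kappa d_1z$, and consequently
\begin{equation}\label{eq:kappa}
|\kappa z|\subseteq|z|,\qquad|\partial\kappa z|\subseteq|d_1z|.
\end{equation}
An additive map of $p$-chains that does not enlarge supports commutes with restrictions. This applies to $d_0$ and to $\kappa$.

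\smallskip
\emph{Step 1: $d_0$ and $\kappa$ are locally constant.}
Let $A\subseteq I^m$ be closed and semialgebraic, of dimension $p$, and let $B=\langle A\rangle^L_{-1}$. A move of degree $a$ changes the dimension by at most $a$ in the upward direction, so $\dim B<p$. Take a triangulation compatible with $A$, $B$ and the pieces. Let $\Omega$ be either a $p$-simplex of $A$, or a union $\sigma\cup\tau\cup\sigma'$ of two $p$-simplices of $A$ and a common facet $\tau\not\subseteq B$. Then $\Omega$ is a connected orientable manifold disjoint from $B$. By Lemma~\ref{lem:piece}(i) it lies in a single piece $U$.

Let $z=[\Omega]\otimes v$, where $[\Omega]$ is the fundamental chain and $v\in E_U$. The support of $\partial z$ misses $\Omega$, and words over $I^m$ that end in $I^m$ map it into itself. Definition~\ref{def:length} gives
\[
|\partial d_0z|\cup|d_1z|\subseteq B\cup|\partial z|,
\]
and this set misses $\Omega$. So $d_0z$ is a $p$-chain in $\Omega$ with no boundary in $\Omega$. Hence $d_0z=[\Omega]\otimes d_\Omega v$, for a differential $d_\Omega$ on $E_U$. If $d_\Omega v=0$, the same argument and~\eqref{eq:kappa} give $\kappa z=[\Omega]\otimes\kappa_\Omega v$ with $\kappa_\Omega v\in\cH_U$; here we use that $\cH$ is constant on $U$.

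Every integer $p$-chain in $\Omega$ is a combination of restrictions of $[\Omega]$. So $d_0$ and $\kappa$ act on all chains in $\Omega$ through $d_\Omega$ and $\kappa_\Omega$. The group of these integer chains is torsion-free and divisible by no prime, hence faithfully flat. It follows that $\kappa_\Omega$ induces an isomorphism $H(E_U,d_\Omega)\simeq\cH_U$.

Call $(U,d_\sigma,\kappa_\sigma)$ the \emph{type} of a $p$-simplex $\sigma$ of $A$. Types are preserved by subdivision, and we have shown that \emph{two $p$-simplices of $A$ with a common facet not contained in $B$ have the same type}.

\smallskip
\emph{Step 2: change of coefficients.}
Let $G$ be the direct sum of the $G^i_q$, with $G^i_q$ in degree $q+i$ and with differential $\nu$. For each type, $(E_U,d_\sigma)$ and $(G_U,\nu)$ are bounded complexes of free abelian groups whose homology is identified with $\cH_U$. So they are homotopy equivalent, compatibly with these identifications. Choose, once for each type, the two maps and the two homotopies.

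Applying these choices simplex by simplex gives a homotopy equivalence between $(C_p(I^m;E),d_0)$ and $(C_p(I^m;G),\nu)$. Each of its four constituents $T$ has length at most $L$. To see this, take a chain $c$ and apply Step~1 to $A=|c|$. Clearly $|Tc|\subseteq|c|$. If a $(p-1)$-simplex $\tau$ is contained neither in $B$ nor in $|\partial c|$, then the simplices of $c$ adjacent to $\tau$ lie in the piece of $\tau$ and have the same type. So $T$ applies the same homomorphism to all of them, and $\tau$ does not occur in $\partial Tc$. Thus $|\partial Tc|\subseteq\langle|c|\rangle^L_{-1}\cup|\partial c|$.

We do this for every $p$ and apply Lemma~\ref{lem:lift} in situation~(a). The result is an $\Oh(n^2L)$-equivalence between $C(I^j;F)$ and the graded group $C(I^m;G)$, with a differential $d'=\nu+d'_1+d'_2+\cdots$, where $d'_i$ lowers $p$ by $i$. On the first page, this equivalence induces the maps $G^0_q\to\cH_q$ of~\eqref{eq:res}.

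\smallskip
\emph{Step 3: triangular form.}
The operator $d'_i$ raises the degree in $G$ by $i-1$. So the only entries of $d'$ that could decrease the index $q$ are those of $d'_1$ from $G^0_q$ to $G^1_{q-1}$. They vanish, because $\nu d'_1=-d'_1\nu$ is zero on $C(I^m;G^0_q)$ and $\nu$ is injective on $G^1_{q-1}$.

It remains to treat the diagonal block of $d'$ on $C(I^m;G^0_q)\oplus C(I^m;G^1_q)$. It has square zero and the form $(x,y)\mapsto(ax+\nu y,\,bx+cy)$. By~\eqref{eq:leray}, $a$ induces $\partial$ on $C(I^m;\cH_q)$, so $a=\partial+\nu\theta$ for an additive map $\theta$. Since $\nu$ is injective and commutes with $\partial$, the maps $\theta$ and $\nu\theta$ have the same length. Conjugate $d'$ by $(x,y)\mapsto(x,y+\theta x)$, for all $q$ at once. This multiplies lengths by a constant and replaces $a$ with $\partial$. The vanishing of the square now reads $\nu b=0$ and $\nu(\partial+c)=0$. So $b=0$ and $c=-\partial$, and we have a normal model.
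\end{proof}

\subsection{Halving the variables}
For a family $\cP$ on $I^j$ and $m<j$, put $l=\lfloor(m+j)/2\rfloor$ and define recursively
\[
\Walls(\cP,m,j)=\cP\cup\Elim_m(\cP)\cup
\begin{cases}
\Proj(\cP)&\text{if }j=m+1,\\
\Walls(\cP,l,j)\cup\Walls(\Elim_l(\cP),m,l)&\text{otherwise.}
\end{cases}
\]
The recursion tree has fewer than $2n$ nodes, and each polynomial is reached from $\cP$ by at most $\lceil\log_2n\rceil+1$ nested exponential steps. So if $\cP$ has format $\Delta$, both the format of $\Walls(\cP,m,j)$ and the cost of computing it are $\Delta^{n^{\Oh(\log n)}}$.

\begin{theorem}\label{thm:short}
There is an absolute constant $C$ with the following property. Let $\cP$ be a family on $I^j$, let $m<j$, and assume $\Walls(\cP,m,j)\subseteq\cQ$. For every free cosheaf $F$ adapted to $\cP$, the complex $C(I^j;F)$ is $L$-equivalent over $I^m$ to a normal model, with
\[
L=(Cn^4)^{1+\lceil\log_2(j-m)\rceil}.
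\]
\end{theorem}

\begin{proof}
We use induction on $j-m$.

\smallskip
\emph{Case 1: $j=m+1$.}
Let $U$ be a piece of $\cQ_m$. Since $\Proj(\cP)\subseteq\cQ_m$, the family $\cP$ cuts $U\times I$ into \emph{cells}: the graphs of continuous functions $0=\xi_0<\xi_1<\dots<\xi_r=1$ and the bands between them. Each cell $Y$ is a union of pieces of $\cQ_{m+1}$, and $F$ has a constant value $F_Y$ on it. Let $E_0$ be the cosheaf on $I^m$ whose value on $U$ is the direct sum of the $F_Y$ over the graphs above $U$, with zero maps between different pieces. Define $E_1$ in the same way from the bands. Let $N=C(I^m;E_0)\oplus C(I^m;E_1)$, with degrees raised by one in the second summand.

On chains with constant coefficients, the pushforward $\pi_*$ and the map $u\mapsto u\times I$ have length at most $2$. The \emph{sweep} $\mathsf s(c)$ is the pushforward of $I\times c$ by $(t,x,y)\mapsto(x,y+t(1-y))$. It has length at most $3$, because
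\[
|\mathsf s(c)|\subseteq\up\,\down|c|,\qquad
|\partial\mathsf s(c)|\subseteq|c|\cup\up\,\down|\partial c|\cup\cut_{1-X_j}\up\,\down|c|.
\]
Combining these maps with $\partial$ and with the maps of Lemma~\ref{lem:piece}(ii), we define three operators of bounded length.
\begin{itemize}
\item The operator $\iota\colon N\to C(I^j;F)$. Let $u$ be an integer chain in $U$ and $v\in F_Y$. If $Y$ is a band, $\iota(u\otimes v)=(u\times I)|_Y\otimes v$. If $Y$ is a graph, $\iota(u\otimes v)$ is the lift of $u$ to $Y$, tensored with $v$. Up to sign, this lift is the part in $Y$ of the boundary of $(u\times I)|_{Y'}$, for an adjacent band $Y'$.
\item The operator $\rho\colon C(I^j;F)\to N$. Its component at a graph $Y$ is $\pi_*(c|_Y)$. For a band $Y$, take the boundary of $c|_Y$ with constant coefficients $F_Y$, restrict it to the lower graph, and apply $\pm\pi_*$. We choose the sign so that $\rho\iota=1$.
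\item The operator $h$ on $C(I^j;F)$, given by $h(c)=\pm\sum_Y\mathsf s(c|_Y)|_Y$, summed over the bands.
\end{itemize}
The quotient $\Fil_p/\Fil_{p-1}$ is generated by graphs over $p$-simplices and by slabs between two such graphs, each contained in one cell. On these generators, $\partial$ and $h$ can be computed in each vertical segment. There $h$ sends a point of a band to the interval that joins it to the top of the band, and kills all other generators. Choose the sign of $h$ so that this interval has boundary ``point minus top''. Then $\Pi_0=1-\partial h-h\partial$ acts as follows. It fixes the points $\xi_i$ and moves every other point to the top of its band. It sends an interval that starts at the bottom of a band to the whole band, and the other intervals in the band to zero. So $\Pi_0$ induces on $\Fil_p/\Fil_{p-1}$ a projector onto the image of $\iota$.

With $r=\rho\Pi_0$ we thus have $r\iota\equiv1$ and $\iota r\equiv\Pi_0$ in situation~(a). Lemma~\ref{lem:lift}, with $e=r\partial\iota$, makes $N$ a complex that is $\Oh(n^2)$-equivalent to $C(I^j;F)$. Proposition~\ref{prop:normal} then gives an $\Oh(n^4)$-equivalence with a normal model.

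\smallskip
\emph{Case 2: $j>m+1$.}
Let $L'=(Cn^4)^{\lceil\log_2(j-m)\rceil}$. By induction, $C(I^j;F)$ is $L'$-equivalent over $I^l$, hence over $I^m$, to a normal model $M$ on $I^l$. Denote its parts by $C(I^l;G_1),\dots,C(I^l;G_t)$, where $t\le2n+2$. Each $G_i$ is free and adapted to $\Elim_l(\cP)$. By induction again, now applied to this family, $C(I^l;G_i)$ is $L'$-equivalent over $I^m$ to a normal model $N_i$ on $I^m$.

In situation~(b), the differential of $M$ is congruent to the direct sum of the maps $\pm\partial$. So $M$ is equivalent to $N_1\oplus\dots\oplus N_t$ modulo negligible operators. Lemma~\ref{lem:lift} provides a differential on this sum for which it is $\Oh(n^2L')$-equivalent to $M$, and hence to $C(I^j;F)$. All its summands are chain groups on $I^m$. By Proposition~\ref{prop:normal}, $C(I^j;F)$ is $\Oh(n^4L')$-equivalent to a normal model. The implied constant does not depend on $C$, so the induction closes for $C$ large enough.
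\end{proof}

We now take $m=0$. Put $L_n=(Cn^4)^{1+\lceil\log_2n\rceil}=n^{\Oh(\log n)}$, and let $\Sk_k(\cQ,\ell)=\langle I^0\rangle^\ell_k\subseteq I^n$ be the union of the sets obtained from a point by words of degree $k$ with at most $\ell$ moves.

\begin{corollary}\label{cor:skeleton}
Let $S\subseteq I^n$ be a closed union of pieces of a family $\cP$, and let $\cQ\supseteq\Walls(\cP,0,n)$.
\begin{enumerate}[(i)]
\item Every class of $H_k(S)$ is represented by a cycle in $S\cap\Sk_k(\cQ,L_n)$.
\item A $k$-cycle in $S\cap\Sk_k(\cQ,\ell)$ that bounds in $S$ already bounds in $S\cap\Sk_{k+1}(\cQ,\ell+L_n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:short} for $F=\Z_S$ gives a complex $N$ of chains on the point $I^0$, chain maps $\iota\colon N\to C(I^n;\Z_S)$ and $r$ in the opposite direction, and a homotopy $h$ with $1-\iota r=\partial h+h\partial$, all of length at most $L_n$. The chains of $\iota(N_k)$ are supported in $\Sk_k(\cQ,L_n)$, which proves~(i). If $z=\partial c$, then $z=\partial(\iota rc+hz)$. Here $\iota rc$ is supported in $\Sk_{k+1}(\cQ,L_n)$ and $hz$ in $\langle|z|\rangle^{L_n}_1$, which proves~(ii).
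\end{proof}

\section{Algorithms}\label{sec:algo}

\subsection{The skeleton algorithm}
Performing the moves of a word one at a time by quantifier elimination would be too expensive. Instead, one linear system gives equations for the result of the whole word. The extraction of lowest coefficients below is the device of Canny's generalized characteristic polynomial~\cite{Canny}.

\begin{lemma}\label{lem:equations}
Let $\cQ$ have format $\Delta$, let $\ell\ge n$ and $0\le k\le n$. With $\Delta^{\ell^{\Oh(1)}}$ operations one can compute, for every $J\subseteq\{1,\dots,n\}$ with $k+1$ elements, a nonzero polynomial $R_J$ in the variables $X_J$ that vanishes on $\Sk_k(\cQ,\ell)$. The degrees of the $R_J$, and the factor by which bit sizes grow, obey the same bound.
\end{lemma}

\begin{proof}
Let $w$ be a word of degree $a$ from $I^0$ to $I^j$, let $e\ge\max(0,-a)$, and let $u_0,\dots,u_{a+e}$ be polynomials of degree at most $\Delta$ in $j+e$ variables. By induction on $w$, we find a nonzero polynomial $R$ such that $R(u_0,\dots,u_{a+e})$ vanishes on $w(I^0)\times I^e$.

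If $w$ is empty, we have $e+1$ polynomials in $e$ variables. Let $E=((e+1)\Delta)^e+1$. The $E^{e+1}$ products $u_0^{i_0}\cdots u_e^{i_e}$ with all exponents less than $E$ lie in a space of dimension at most $((e+1)\Delta E)^e<E^{e+1}$. Linear algebra gives a relation $R$.

Otherwise, let $w'$ be $w$ without its last move. If that move is $\up$, then $w(I^0)\times I^e=w'(I^0)\times I^{e+1}$ and we use $w'$ and $e+1$. If it is $\down$, we regard the $u_i$ as polynomials in one more variable and use $w'$ and $e$. If it is $\cut_f$, take a relation $R'(f,u_0,\dots,u_{a+e})=0$ on $w'(I^0)\times I^e$. Divide $R'$ by the largest possible power of its first variable, obtaining $R''$. Then $R''(f,u_0,\dots,u_{a+e})$ vanishes on $(w'(I^0)\setminus\{f=0\})\times I^e$ and on its closure. So the nonzero polynomial $R=R''(0,\cdot)$ has the required property.

Apply this with $e=0$ and with the variables $X_J$ as the $u_i$. For a word with at most $\ell$ moves, the recursion ends with $e\le\ell$. It solves a single linear system, of size $(\ell\Delta)^{\Oh(\ell^2)}$, and returns a polynomial of degree $(\ell\Delta)^{\Oh(\ell)}$. Let $R_J$ be the product of the results over the at most $(\Delta+2)^{\ell+1}$ relevant words.
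\end{proof}

Let $V_k(\cQ,\ell)\supseteq\Sk_k(\cQ,\ell)$ be the set of common zeros of the $R_J$ in $I^n$; for $k=n$ it is $I^n$. It has dimension at most $k$, since none of its projections on $k+1$ coordinates has interior points. The next lemma allows us to apply Corollary~\ref{cor:skeleton}(ii) to this larger set.

\begin{lemma}\label{lem:back}
If a family $\cQ'$ on $I^n$ contains the $R_J$, then every $k$-chain $z$ supported in $V_k(\cQ,\ell)$ is supported in $\Sk_k(\cQ',2n)$.
\end{lemma}

\begin{proof}
Every nonempty open part of $|z|$ has dimension $k$, so one of its projections on $k$ coordinates has interior points. Hence, for $x$ in a dense subset of $|z|$, there is a set $J_0$ of $k$ indices such that no univariate polynomial $R_{J_0\cup\{i\}}(x_{J_0},X_i)$, with $i\notin J_0$, is zero. Each of them vanishes at $x_i$. Start from $I^n=\up^n(I^0)$ and cut successively by the $n-k$ polynomials $R_{J_0\cup\{i\}}$. By induction, the current set contains all the points of $I^n$ that agree with $x$ on $J_0$ and on the indices already used. So $x$ lies in the closed set $\Sk_k(\cQ',2n)$.
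\end{proof}

\begin{algo}
\begin{description}
\item[Input] A family $\cP$ on $I^n$, a union $S$ of sign sets of $\cP$, and $0\le k<n$.
\item[Precondition] $S$ is closed.
\item[Output] Compact sets $A\subseteq A'\subseteq S$ with $\dim A\le k$ and $\dim A'\le k+1$.
\item[Postcondition] $H_k(S)$ is isomorphic to the image of $H_k(A)\to H_k(A')$.
\end{description}
\begin{algorithmic}
\Function{Skeleton}{$\cP,S,k$}
\State $\cQ\gets\Walls(\cP,0,n)$
\State $A\gets S\cap V_k(\cQ,L_n)$
\State $\cQ'\gets\cQ\cup\{\text{the equations $R_J$ of }V_k(\cQ,L_n)\}$
\State $A'\gets A\cup\big(S\cap V_{k+1}(\cQ',2n+L_n)\big)$
\State \Return $(A,A')$
\EndFunction
\end{algorithmic}
\caption{\textsc{Skeleton}}
\end{algo}

\begin{proposition}\label{prop:skeleton}
Algorithm \textsc{Skeleton} is correct. If $\cP$ has format $\Delta$, then the cost of the algorithm, the format of its output and the factor by which bit sizes grow are all $\Delta^{n^{\Oh(\log n)}}$.
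\end{proposition}

\begin{proof}
By Corollary~\ref{cor:skeleton}(i), the map $H_k(A)\to H_k(S)$ is onto. By Lemma~\ref{lem:back} and Corollary~\ref{cor:skeleton}(ii), applied to $\cQ'$, a $k$-cycle of $A$ that bounds in $S$ bounds in $A'$. So $H_k(A)\to H_k(S)$ and $H_k(A)\to H_k(A')$ have the same kernel, which gives the postcondition. The computation of $\cQ$ and each of the two uses of Lemma~\ref{lem:equations} raise the format to a power $n^{\Oh(\log n)}$, and the bounds follow.
\end{proof}

\subsection{Homology near the top dimension}
The pair $(A,A')$ is tractable because only incidences in codimension one are needed.

\begin{proposition}\label{prop:top}
Let $A\subseteq A'\subseteq\R^n$ be compact semialgebraic sets with $\dim A\le k$ and $\dim A'\le k+1\le n$. An exponential step produces matrices with entries in $\{-1,0,1\}$ from which the rank and the torsion coefficients of the image of $H_k(A)\to H_k(A')$ are computed in polynomial time.
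\end{proposition}

\begin{proof}
Let $\pi_d$ be the projection on the first $d$ coordinates. We construct compact sets $A'=A_{k+1}\supseteq A_k\supseteq A_{k-1}\supseteq A_{k-2}$, with $\dim A_d\le d$ and $A_d=\varnothing$ for $d<0$, and linear coordinates such that, for the nonnegative $d\in\{k+1,k,k-1\}$:
\begin{enumerate}[(1)]
\item $\pi_d$ has finite fibers on $A_d$;
\item $\pi_d$ maps each connected component of $A_d\setminus A_{d-1}$, called a \emph{$d$-sheet}, homeomorphically onto an open subset of $\R^d$;
\item $A\subseteq A_k$, and every $k$-sheet is contained in $A$ or disjoint from it.
\end{enumerate}

Suppose that $A_d$ is constructed. If $\pi_i$ has finite fibers on $A_d$ for some $i>d$, then $\pi_i(A_d)$ has empty interior. So the product $P$ of the nonzero polynomials in a quantifier-free description of $\pi_i(A_d)$ vanishes on this set. A substitution $X_a\mapsto X_a+c_aX_i$ ($a<i$), with integers $0\le c_a\le\deg P$ found by trial, makes the leading coefficient of $P$ in $X_i$ constant. Then $\pi_{i-1}$ has finite fibers on $A_d$. At most $n$ repetitions give~(1), and they do not change the format of $A_d$. For $d\le k$ we start from $i=d+1$, so the properties already obtained for larger $d$ are preserved.

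Let $Y$ be a compact semialgebraic set with finite fibers over $\R^d$. Call a point of $Y$ \emph{regular} if some open box around it meets $Y$ in the graph of a continuous map defined on the projection of the box. This is expressed with a bounded number of quantifier blocks. The other points form a closed set of dimension less than $d$, and $Y$ is a finite covering space over the complement of their projection. Apply this to $A_d$ and to its images $Y_i$ in the coordinates $(x_1,\dots,x_d,x_i)$, for $i>d$. Let $B\subseteq\R^d$ be the union of the projections of the irregular points of these sets. Add to $B$ the projection of $A$ if $d=k+1$, and that of $A\cap\overline{A_k\setminus A}$ if $d=k$. Then $B$ is compact of dimension less than $d$, and we put $A_{d-1}=A_d\cap\pi_d^{-1}B$. Over a component of $\R^d\setminus B$ the coverings $Y_i$ are trivial, since their fibers are ordered. Hence so is $A_d$, which gives~(2). Property~(3) holds by the choice of $B$. There are at most three rounds, so the construction and the description of all the sheets form an exponential step.

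Orient the $d$-sheets by $\pi_d$. They are a basis of the group $\Lambda_d$ of the $d$-chains in $A_d$ with boundary in $A_{d-1}$, and we have a complex $\Lambda_{k+1}\to\Lambda_k\to\Lambda_{k-1}$. Since $\dim A\le k$, the group $H_k(A)$ is the group $Z$ of the cycles of $\Lambda_k$ that involve only sheets contained in $A$. A $(k+1)$-chain in $A'$ with boundary in $A$ belongs to $\Lambda_{k+1}$. So the image we want is
\[
Z/(Z\cap\partial\Lambda_{k+1}).
\]
Once the two boundary matrices are known, Hermite and Smith normal forms compute this group in polynomial time~\cite{KannanBachem}.

It remains to find the coefficient of a $(d-1)$-sheet $\Gamma'$ in the boundary of a $d$-sheet $\Gamma$. Let $\Gamma^\pm$ be the set of the points $x$ that lie in the closure of
\[
\{y\in\Gamma\mid\pi_{d-1}y=\pi_{d-1}x,\ \pm(y_d-x_d)>0\}.
\]
By Hardt's theorem, the coefficient can be read in a generic fiber of $\pi_{d-1}$. In such a fiber $\Gamma$ is a curve, oriented by $y_d$, on which $y_d$ is injective. So at most one branch arrives at a given point $x$ and at most one leaves it. The coefficient is therefore $(-1)^{d-1}(1_{\Gamma^-}(x)-1_{\Gamma^+}(x))$, for all $x\in\Gamma'$ outside a set of dimension less than $d-1$. In other words, it is the only value that this function takes on a subset of $\Gamma'$ whose projection has interior points in $\R^{d-1}$. This is decided by sentences with a bounded number of quantifier blocks.
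\end{proof}

\subsection{Homology of arbitrary semialgebraic sets}
We finally reduce to closed subsets of the cube. The substitution $X_i\mapsto\frac1{1-X_i}-\frac1{X_i}$ comes from a homeomorphism of $(0,1)^n$ onto $\R^n$. We perform it and multiply each polynomial by $\prod_i(X_i(1-X_i))^D$. Then we list the sign sets and evaluate $\Phi$ on each of those in the open cube. So we may assume that $W\subseteq(0,1)^n$ is given as a union of sign sets of a family $\cP$ with at most $s+2n$ members, of degree at most $2nD$.

Let $W_{\delta,\e}\subseteq I^n$ be obtained by replacing, in each of these sign sets, the conditions $f>0$, $f<0$ and $f=0$ with $f\ge\delta$, $f\le-\delta$ and $|f|\le\e$. For $t=(\delta_{n+1},\e_{n+1},\dots,\delta_0,\e_0)\in I^r$, where $r=2n+4$, put
\[
T_t=W_{\delta_0,\e_0}\cup\dots\cup W_{\delta_{n+1},\e_{n+1}}.
\]
Gabrielov and Vorobjov~\cite[Lemma~1.9 and Theorem~1.10]{GV} proved that the compact set $T_t$ is homotopy equivalent to $W$ for $1\gg t_1\gg\dots\gg t_r$. This construction is also the starting point of~\cite{BCT2}, where $t$ is chosen from the condition number. We need a choice that works for all data.

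\begin{lemma}\label{lem:param}
An exponential step computes $t\in I^r$ such that $H_*(T_t)\simeq H_*(W)$.
\end{lemma}

\begin{proof}
The set $T=\{(t,x)\in I^r\times I^n\mid x\in T_t\}$ is a closed union of sign sets of the family $\cP'$ formed by the polynomials $f\pm t_i$, for $f\in\cP$, and the equations of the facets of the cube. Apply Proposition~\ref{prop:elim}, in $r+n$ variables, to $\Z_T$. By~\eqref{eq:stalk}, the homology of $T_t$ is constant on each piece of $\Elim_r(\cP')$.

Let $\Delta$ be the format of this family. For each nonzero member, divide the absolute value of the dominant coefficient by the sum of the absolute values of all the coefficients. Let $\eta$ be half the least of these ratios. Every member then has constant sign on the connected region $R_\eta$ of~\eqref{eq:region}, which therefore lies in one piece. This region contains parameters to which the theorem of Gabrielov and Vorobjov applies. So we may take $t_1=\eta$ and $t_{i+1}=t_i^{\Delta+1}$.
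\end{proof}

\begin{algo}
\begin{description}
\item[Input] Polynomials $f_1,\dots,f_s$ and a Boolean formula $\Phi$ defining $W\subseteq\R^n$.
\item[Output] The homology groups of $W$.
\end{description}
\begin{algorithmic}
\Function{Homology}{$f_1,\dots,f_s,\Phi$}
\State move $W$ into $(0,1)^n$ and compute $t$ by Lemma~\ref{lem:param}
\State $\cP_t\gets$ the family on $I^n$ that describes $T_t$
\For{$k=0,\dots,n-1$}
\State $(A,A')\gets\textsc{Skeleton}(\cP_t,T_t,k)$
\State $H_k\gets$ the image of $H_k(A)\to H_k(A')$, by Proposition~\ref{prop:top}
\EndFor
\State \Return $H_0,\dots,H_{n-1}$
\EndFunction
\end{algorithmic}
\caption{\textsc{Homology}}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A compact semialgebraic subset of $\R^n$ has no homology in degrees $k\ge n$. So Algorithm \textsc{Homology} is correct, by Lemma~\ref{lem:param} and Propositions~\ref{prop:skeleton} and~\ref{prop:top}.

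The formula $\Phi$ is used only at the start, once for each sign set. The family $\cP_t$ has format $(nsD)^{\Oh(1)}$. By Proposition~\ref{prop:skeleton}, each pair $(A,A')$ is computed with $(sD)^{n^{\Oh(\log n)}}$ operations and has format $(sD)^{n^{\Oh(\log n)}}$. The exponential step of Proposition~\ref{prop:top} preserves bounds of this form. This proves~(i).

On integer data, after clearing the denominators of $t$, each of these stages multiplies bit sizes by at most $(sD)^{n^{\Oh(\log n)}}$. This proves~(ii).

Finally, for arbitrary real coefficients, the torsion coefficients are computed in polynomial bit time from matrices of size $(sD)^{n^{\Oh(\log n)}}$ with entries in $\{-1,0,1\}$. Their total bit size is thus $(sD)^{n^{\Oh(\log n)}}$, which proves~(iii).
\end{proof}

\end{document}
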